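\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\sch}{\mathrm{sch}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\trf}{\mathrm{trf}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sym}{\mathfrak{S}}

\title{Tautological classes, mapping tori and cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
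A class $u\in H^p(BG;\bQ)$ defines family higher signatures $\kappa_{\cL_k,u}$ for oriented manifold bundles whose total space maps to $BG$. For the top class of a surface group, Ebert showed that these vanish on all bundles with odd-dimensional fibres if the genus is at least two, but not if it is one.

We show that for an arbitrary group and even $p$, vanishing is equivalent to the cut-and-paste invariance of the higher signature of $u$. We verify this condition for all top-degree classes of cubulated hyperbolic groups of even rational cohomological dimension. For fundamental groups of compact $3$-manifolds, we show that it holds precisely for the degree two classes which vanish on tori. We also find an unbounded class which satisfies it.

As a by-product, no closed aspherical manifold of even dimension with cubulated hyperbolic fundamental group fibres smoothly over the circle.
\end{abstract}

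\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a discrete group and $u\in H^p(BG;\bQ)$. A bundle $\pi:E\to X$ of closed oriented smooth $n$-manifolds and a map $f:E\to BG$ determine classes
\[
\kappa_{\cL_k,u}(E,f):=\pi_!(\cL_k(T_vE)\cup f^*u)\in H^{4k+p-n}(X;\bQ).
\]
Here $T_vE$ is the vertical tangent bundle, and $\cL=\sum_k\cL_k$ is the multiplicative class of the power series $\frac{x/2}{\tanh(x/2)}$. Over a point, one recovers the higher signature
\[
\sign_u(M,f):=\langle\cL(TM)\cup f^*u,[M]\rangle .
\]

Ebert \cite{Ebert} studied the question of whether these classes vanish when $n$ is odd. His main theorem answers it for the fundamental group $\Gamma_g$ of a closed oriented surface $\Sigma_g$. For $0\neq u\in H^2(B\Gamma_g;\bQ)$, the classes always vanish if $g\geq2$, and they do not if $g=1$. He also showed that vanishing fails for every nonzero class of odd degree of any group \cite[Theorem 1.2]{Ebert}, so only even $p$ needs to be considered.

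We extend his theorem to two large classes of groups. A hyperbolic group is \emph{cubulated} if it acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. A class $u\in H^2(BG;\bQ)$ is \emph{atoroidal} if its pullback along each homomorphism $\bZ^2\to G$ is zero. We write $\cd_\bQ$ for the rational cohomological dimension.

\begin{thm}\label{thm:main}
Let $G$ be a group and $u\in H^p(BG;\bQ)$, with $p\geq 2$ even.
\begin{enumerate}
\item If $G$ is a cubulated hyperbolic group and $p=\cd_\bQ G$, then $\kappa_{\cL_k,u}(E,f)=0$ for all $k$, all bundles $E\to X$ of odd fibre dimension and all $f:E\to BG$.
\item The same conclusion holds if $G$ is the fundamental group of a compact $3$-manifold, $p=2$ and $u$ is atoroidal.
\item If $p=2$ and $u$ is not atoroidal, then for each odd $n\geq3$ and each $k$ with $4k+2\geq n$, some bundle of $n$-manifolds has $\kappa_{\cL_k,u}(E,f)\neq0$.
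\end{enumerate}
\end{thm}

Part (3) is a direct consequence of Ebert's work; it shows that (2) is sharp. Part (1) covers all of $H^2$ for finitely presented $C'(1/6)$ groups \cite{Wise} and hyperbolic free-by-cyclic groups \cite{HagenWise}. It also covers the top class of each even-dimensional closed aspherical manifold with cubulated hyperbolic fundamental group, such as the strict hyperbolizations treated in \cite{LafontRuffoni}.

Two general results lie behind Theorem \ref{thm:main}. The first is a necessary and sufficient condition for vanishing, valid for all groups. By a \emph{mapping torus} we mean a closed oriented manifold, possibly disconnected, which fibres smoothly over $S^1$.

\begin{thm}\label{thm:criterion}
For any group $G$ and $u\in H^p(BG;\bQ)$ with $p$ even, the following are equivalent.
\begin{enumerate}
\item $\kappa_{\cL_k,u}(E,f)=0$ for all $k$ and all $(E,f)$ of odd fibre dimension.
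\item $\sign_u(M,f)=0$ for all mapping tori $M$ and all $f:M\to BG$.
\item $\sign_u$ is invariant under cutting and pasting over $BG$, in the sense of \cite{KKNO}.
\end{enumerate}
If $\sign_u(M,f)\neq0$ for a mapping torus $M$, then for each odd $n>\dim M$ and each $k$ with $4k+p\geq n$, some bundle of $n$-manifolds has $\kappa_{\cL_k,u}\neq0$.
\end{thm}

In even degrees, Ebert's question is thus the same as the question of which higher signatures are cut-and-paste invariants. The latter was raised by Lott \cite{Lott} and Leichtnam--Lott--Piazza \cite{LLP}; see also \cite{LLK}. The equivalence of (2) and (3) is classical \cite{KKNO}. The step from (2) to (1) is short and rests on open book decompositions. This use of open books goes back to Neumann \cite{Neumann}, and also appears in \cite{KastenholzReinhold,MTW}.

Most of the work goes into the second result.

\begin{thm}\label{thm:cubulated}
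Let $G$ be a cubulated hyperbolic group with $\cd_\bQ G=2m\geq2$, and let $u\in H^{2m}(BG;\bQ)$. Then the restriction of $u$ to some finite index subgroup $G'$ is a linear combination of pullbacks of the top class of $(\Sigma_2)^m$ along homomorphisms $G'\to(\Gamma_2)^m$.
\end{thm}

\begin{cor}\label{cor:manifolds}
Let $N$ be a closed oriented aspherical smooth $2m$-manifold, $m\geq 1$, with cubulated hyperbolic fundamental group. Then a finite cover of $N$ maps to $(\Sigma_2)^m$ with nonzero degree, and each map from a $2m$-dimensional mapping torus to $N$ has degree zero. In particular, no finite cover of $N$ is a mapping torus or an open book.
\end{cor}

Twisted signatures as obstructions of this kind were studied by Gromov \cite{Gromov96}. Manin, Tshishiku and Weinberger \cite{MTW} recently excluded open books on locally symmetric manifolds whose Lie group has discrete series. In dimension $4$, the statement about mapping tori also follows from the work of Bucher and Neofytidis \cite{BucherNeofytidis}. Earlier results on virtual domination are due to Gaifullin \cite{Gaifullin}, for certain reflection groups, and to Sun \cite{Sun}, for hyperbolic $3$-manifolds.

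Theorem \ref{thm:cubulated} is proved in \S\ref{sec:cubulated}. It uses the separability theorems of Agol and Haglund--Wise, together with a variant of the hyperplane bending of Fioravanti and Hagen \cite{FioravantiHagen}. Theorem \ref{thm:main} (2) is proved in \S\ref{sec:three}, by combining Agol's virtual fibring criterion \cite{Agol08} with the branched covers of Kodaira \cite{Kodaira} and Atiyah \cite{Atiyah}.

Ebert's general vanishing theorem \cite[Theorem 1.4]{Ebert} concerns the super Chern character $\sch$ of flat hermitian vector bundles. Characteristic classes of such bundles are bounded \cite{Gromov82}, and so are their transfers and linear combinations. Our last result shows that they do not account for all vanishing.

\begin{thm}\label{thm:unbounded}
Let $H$ be the integral Heisenberg group, $Z\cong\bZ$ its centre and $G=H*_ZH$. Let $u\in H^2(BG;\bQ)$ be the image of a generator of $H^1(BZ;\bZ)$ under the Mayer--Vietoris boundary map. Then $u$ is not bounded, but satisfies the conditions of Theorem \ref{thm:criterion}.
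\end{thm}

Two natural statements are not settled here. We do not know whether Theorem \ref{thm:main} (1) holds in all even degrees, or whether Theorem \ref{thm:main} (2) holds for all groups.

\section{Proof of the vanishing criterion}\label{sec:criterion}

Unless coefficients are displayed, homology and cohomology are rational from now on.

\subsection{Reduction to mapping tori}

The second half of the following lemma is known; compare \cite{Neumann,KastenholzReinhold}.

\begin{lem}\label{lem:openbook}
A closed oriented manifold with an open book decomposition receives a degree one map from a mapping torus. For any space $X$ and odd $d$, the group $H_d(X)$ is spanned by images of fundamental classes of mapping tori.
\end{lem}

\begin{proof}
Let $Q$ be an open book with page $P$ and monodromy $\phi$, so that $\phi$ is the identity near $\partial P$. As a space, $Q$ is obtained from $P_\phi:=P\times[0,1]/(x,1)\sim(\phi(x),0)$ by collapsing each circle $\{x\}\times S^1$ with $x\in\partial P$. The manifold
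\[
T:=P_\phi\cup_{\partial P\times S^1}-(P\times S^1)
\]
fibres over $S^1$. Map $P_\phi$ to $Q$ by the quotient map, and $P\times S^1$ by the projection onto a page. This gives a map $T\to Q$ of degree one.

By Thom's theorem, $H_d(X)$ is spanned by images of closed oriented $d$-manifolds. If $d\geq3$ is odd, each of these is an open book \cite{Alexander,Lawson,Quinn}. The case $d=1$ is clear.
\end{proof}

\begin{proof}[Proof of the equivalences in Theorem \ref{thm:criterion}]
By \cite[Chapter 1]{KKNO}, the cut-and-paste relations generate the subgroup of $\Omega^{\mathrm{SO}}_*(BG)$ which consists of the classes of mapping tori. As $\sign_u$ is a bordism invariant, (2) and (3) are equivalent.

If $E\to T$ is a smooth bundle over a closed oriented manifold, then $TE$ is the sum of $T_vE$ and the pullback of $TT$. Hence
\begin{equation}\label{eqn:totalspace}
\sign_u(E,f)=\pm\sum_k\langle\cL(TT)\cup\kappa_{\cL_k,u}(E,f),[T]\rangle.
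\end{equation}
Since $p$ is even, $\sign_u$ is zero on odd-dimensional manifolds. So the case $T=S^1$ shows that (1) implies (2).

Suppose that (1) fails for $E\to X$, and let $k$ be minimal with $\kappa_{\cL_k,u}(E,f)\neq0$. The degree $d=4k+p-n$ is odd. By Lemma \ref{lem:openbook}, there is a $d$-dimensional mapping torus $T$ with a map $T\to X$ on which this class evaluates nontrivially. Let $E_T\to T$ be the pullback, which we may take to be a smooth bundle. The composition $E_T\to T\to S^1$ is a submersion, so $E_T$ is a mapping torus.

Apply \eqref{eqn:totalspace} to $E_T$. The terms of index less than $k$ vanish by minimality, and those of larger index vanish for degree reasons. Therefore
\[
\sign_u(E_T,f)=\pm\langle\kappa_{\cL_k,u}(E_T,f),[T]\rangle\neq0,
\]
and (2) fails.
\end{proof}

The last assertion of Theorem \ref{thm:criterion} is proved in \S\ref{sec:nontriviality}.

\subsection{Finite covers and surface classes}

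For even $p$, let $V^p(G)\subset H^p(BG)$ be the subspace of all classes which satisfy the conditions of Theorem \ref{thm:criterion}.

\begin{lem}\label{lem:formal}
The subspaces $V^p$ are preserved by pullback along homomorphisms and by transfer from subgroups of finite index. If the restriction of $u\in H^p(BG)$ to a finite index subgroup $G'$ lies in $V^p(G')$, then $u\in V^p(G)$.
\end{lem}

\begin{proof}
The claim about pullbacks is clear. Given $f:M\to BG$, let $f':M'\to BG'$ be the induced finite cover. If $M$ is a mapping torus, so is $M'$, and $\sign_{\trf(v)}(M,f)=\sign_v(M',f')$. This proves the claim about transfers. Finally, $\trf(u|_{G'})=[G:G']u$.
\end{proof}

\begin{defn}
A class $u\in H^{2m}(BG)$, $m\geq1$, is a \emph{surface class} if it satisfies the conclusion of Theorem \ref{thm:cubulated}.
\end{defn}

\begin{lem}\label{lem:surfaceclasses}
Linear combinations, cup products and transfers of surface classes are surface classes. Each surface class of degree $2m$ lies in $V^{2m}(G)$.
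\end{lem}

\begin{proof}
For linear combinations and products, intersect the subgroups involved. The restriction of $\trf(v)$, $v\in H^*(BG')$, to the normal core of $G'$ is a sum of conjugates of the restriction of $v$. This deals with transfers.

By \cite[Lemma 3.1]{Ebert}, there is a flat hermitian bundle $W\to\Sigma_2$ of signature $(1,1)$ whose super Chern character is $-2$ times the top class. Thus $\sch(W^{\boxtimes m})$ is $(-2)^m$ times the top class of $(\Sigma_2)^m$. By \cite[Theorem 1.4]{Ebert}, the fibre integral of $\cL(T_vE)\cup\sch$ vanishes for each flat hermitian bundle on a bundle $E$ of odd fibre dimension. So the top class lies in $V^{2m}((\Gamma_2)^m)$, and Lemma \ref{lem:formal} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1) and Corollary \ref{cor:manifolds}, assuming Theorem \ref{thm:cubulated}]
The first statement follows from Lemma \ref{lem:surfaceclasses}.

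For the corollary, let $u$ be the top class of $N$. One of the pullbacks in Theorem \ref{thm:cubulated} is nonzero, which gives the map of nonzero degree. If $\dim M=2m$, then $\sign_u(M,f)$ is the degree of $f:M\to N$, so this degree vanishes for mapping tori. Open books are excluded by Lemma \ref{lem:openbook}.
\end{proof}

\section{The case of cubulated hyperbolic groups}\label{sec:cubulated}

We first show that the cup product of two hyperplane classes is a surface class. We then enlarge the cube complex until a given top-degree class is a sum of transfers of products of hyperplane classes.

\subsection{Background on cubulations}

By Agol's theorem \cite{Agol13}, a cubulated hyperbolic group is virtually special, and in particular virtually torsion-free. It suffices to prove Theorem \ref{thm:cubulated} for a finite index subgroup. So in this section, $G$ is a \emph{torsion-free} cubulated hyperbolic group.

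A \emph{cubulation} is a $\mathrm{CAT}(0)$ cube complex $Y$ with a proper cocompact $G$-action. We use the $\mathrm{CAT}(0)$ metric, and \emph{halfspaces} are the open components of the complement of a hyperplane. For $S\subset Y$, let $\Lambda S\subset\partial G$ be the limit set, and put
\[
S^\infty:=\partial G\setminus\Lambda(Y\setminus S).
\]
A finite index subgroup $G'$ is \emph{$L$-sparse} if for each hyperplane $H$ and each $g\in G'$, either $g$ preserves both halfspaces of $H$, or $d(H,gH)>L$. We need three facts.

\medskip
\noindent\textbf{(C1)} \emph{Quasiconvex subgroups of $G$ are separable} \cite{Agol13,HW08}.

It follows that $L$-sparse normal subgroups exist for each $L$. Indeed, let $K$ be the stabilizer of a halfspace of $H$. The elements $g\notin K$ with $d(H,gH)\leq L$ form finitely many double cosets $Kg_jK$. Choose a normal subgroup $G'$ of finite index with $g_j\notin G'K$ for all $j$. Now intersect these subgroups over the finitely many orbits of hyperplanes.

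\medskip
\noindent\textbf{(C2)} \emph{If hyperplanes $H_1,\ldots,H_p$ have a common point, there is a $1$-sparse subgroup $G'$ such that the images of the $H_i$ in $G'\backslash Y$ have connected intersection.}

This is the connected intersection theorem of Haglund and Wise \cite[Theorem 4.25]{HW12}, see also \cite{Shepherd}. One applies it to the cubical subdivision of the quotient by a $1$-sparse subgroup, in which hyperplanes are locally convex subcomplexes.

\medskip
\noindent\textbf{(C3)} \emph{Let $P\subset Y$ be such that $P$ and $Y\setminus P$ both contain vertices. Suppose that a quasiconvex subgroup preserves $P$ and acts cocompactly on its frontier. Add the translates of the partition $\{P,Y\setminus P\}$ to the walls of $Y^{(0)}$ given by the hyperplanes. Then the dual cube complex $Y^+$ is a cubulation.}

Cocompactness is Sageev's theorem \cite{Sageev,HruskaWise}; see also \cite[\S2]{FioravantiHagen}. The action is proper since the old walls are retained.

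There is an equivariant map $Y^{(0)}\to Y^+$. If $Q$ is $P$, $Y\setminus P$ or a halfspace of $Y$, it determines a halfspace $Q^+$ of $Y^+$, and disjoint sets determine disjoint halfspaces. The hyperplane of $Q^+$ is cocompact under the stabilizer of $Q\cap Y^{(0)}$. Hence $Q^+$ is at finite Hausdorff distance from the image of $Q\cap Y^{(0)}$, and these two sets have the same limit set. A cubulation obtained from $Y$ by finitely many such steps is called a \emph{refinement} of $Y$.

\medskip
For a halfspace $P$, let $f_P:Y\to[0,1]$ be the function which is affine on cubes, equal to $1$ on the vertices in $P$ and equal to $0$ on all other vertices. We compute cohomology with piecewise polynomial differential forms and put $\omega_P:=df_P$. For a finite index subgroup $G'$, the locally finite sum $\sum_{Q\in G'P}\omega_Q$ defines a class
\[
[P]_{G'}\in H^1(G'\backslash Y)=H^1(BG').
\]

\subsection{Two sparse families of hyperplanes}

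Consider a broken geodesic in $Y$ with vertices $x_0,\ldots,x_{k+1}$ such that
\begin{itemize}
\item $x_i$ is the point of $[x_i,x_{i+1}]$ closest to $x_{i-1}$, for $1\leq i\leq k$;
\item $d(x_i,x_{i+1})>R$ for $1\leq i<k$.
\end{itemize}
Each subpath of length at most $R$ is a $(3,0)$-quasigeodesic. By the local-to-global principle and the stability of quasigeodesics \cite[Chapitre 3]{CDP}, there are constants $R$ and $D$, depending only on $Y$, such that each such path is within Hausdorff distance $D$ of $[x_0,x_{k+1}]$. We fix them so that $R>2D+1$, and call these paths \emph{admissible}.

Let $\cF_1$ and $\cF_2$ be disjoint sets of hyperplanes, such that distinct members of the same set are more than $R$ apart. Their \emph{crossing graph} has vertex set $\cF_1\sqcup\cF_2$, with an edge for each pair of crossing hyperplanes. It is bipartite.

\begin{lem}\label{lem:forest}
\mbox{}
\begin{enumerate}
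\item Let $J_0,\ldots,J_k$, $k\geq 1$, be a path without backtracking in the crossing graph. Let $x_0\in J_0$, and let $x_i$ be the nearest point projection of $x_{i-1}$ to $J_i$. Let $x_{k+1}$ lie in the closure of a halfspace of $J_k$ which does not contain $x_{k-1}$. Then $x_i\in J_{i-1}\cap J_i$ for $1\leq i\leq k$, and $x_0,\ldots,x_{k+1}$ is admissible.
\item The crossing graph is a forest, and the union of the hyperplanes in any of its components is $D$-quasiconvex.
\end{enumerate}
\end{lem}

\begin{proof}
(1): If $J$ and $J'$ cross, the shortest geodesic from a point of $J$ to $J\cap J'$ ends orthogonally to $J'$, by the product structure of the carrier of $J'$. So the projection to $J'$ maps $J$ into $J\cap J'$, which gives $x_i\in J_{i-1}\cap J_i$.

For $i<k$, the segment $[x_i,x_{i+1}]$ lies in $J_i$. The last segment lies in a closed halfspace, in which $x_k$ is the point closest to $x_{k-1}$. This verifies the first condition for admissibility. For $1\leq i<k$, the segment $[x_i,x_{i+1}]$ joins $J_{i-1}$ to $J_{i+1}$. These are distinct members of the same family, so the second condition holds.

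(2): A cycle $J_0,\ldots,J_k=J_0$ would give a closed admissible path, by taking $x_{k+1}=x_0$. Such a path has diameter at most $2D$, but it contains a segment longer than $R$. So there are no cycles. By (1), any two points in the union of a component are joined by an admissible path inside that union.
\end{proof}

\subsection{Products of hyperplane classes}

\begin{prop}\label{prop:twohyperplanes}
For halfspaces $P_1,P_2$ and a finite index subgroup $G'$, the product $[P_1]_{G'}\cup[P_2]_{G'}$ is a surface class.
\end{prop}

\begin{proof}
On a smaller subgroup $G''$, the class $[P_i]_{G'}$ is a sum of classes $[gP_i]_{G''}$. By bilinearity, we may therefore assume that $G'$ is $R$-sparse. Let $H_i$ be the hyperplane of $P_i$ and $\cF_i:=G'H_i$. If $\cF_1=\cF_2$, the two classes agree up to sign and their product is zero. So assume that $\cF_1\neq\cF_2$.

Define $\varphi_i:G'\backslash Y\to\bR/\bZ$ to be $f_Q$ on the carrier of the hyperplane of $Q\in G'P_i$, and $0$ elsewhere. Our product is the pullback of the top class of $T^2$ along $\varphi=(\varphi_1,\varphi_2)$. The set
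\[
T_0:=\{(s,t)\in T^2\mid s\in[\tfrac14,\tfrac34]\text{ or }t\in[\tfrac14,\tfrac34]\}
\]
is the complement of an open disc. Let $U_1,\ldots,U_r$ be the components of $\varphi^{-1}(T_0)$.

The preimage of $\varphi^{-1}(T_0)$ in $Y$ is the union of the closed $\frac14$-neighbourhoods of the members of $\cF_1\sqcup\cF_2$. These form a locally finite family of convex polyhedra, whose nerve is the crossing graph. By Lemma \ref{lem:forest} (2), each component of their union is simply connected and quasiconvex. Hence $\pi_1(U_j)\to G'$ is injective with quasiconvex image.

Send the standard generators of the free group $\pi_1(T_0)$ to $(12)$ and $(23)$ in the symmetric group $\Sym_3$. The boundary loop goes to a $3$-cycle. So the associated threefold cover $\hat T_0\to T_0$ has one boundary component and genus $2$. It extends to a branched cover
\[
q:\Sigma_2=\hat T_0\cup D^2\to T^2
\]
of degree $3$.

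The kernel $K_j$ of $\pi_1(U_j)\to\pi_1(T_0)\to\Sym_3$ has finite index in $\pi_1(U_j)$, so it is separable by (C1). Thus there is a normal subgroup $G''\subset G'$ of finite index with $G''\cap\pi_1(U_j)\subset K_j$ for all $j$. Let $\varphi'':G''\backslash Y\to T^2$ be the induced map. Its restriction to $(\varphi'')^{-1}(T_0)$ lifts to $\hat T_0$, and the lift sends the frontier of this set into $\partial\hat T_0$. By Tietze's theorem, it extends to a map $\psi:G''\backslash Y\to\Sigma_2$ which sends the complement into $D^2$.

The maps $q\circ\psi$ and $\varphi''$ agree on $(\varphi'')^{-1}(T_0)$, and both send the complement into the same closed disc. They are therefore homotopic. So the restriction of our product to $G''$ is three times the pullback of the top class of $\Sigma_2$ along $\psi$.
\end{proof}

There is a transfer map $\trf:H^p_c(Y)\to H^p(BG)$, given on forms by $\omega\mapsto\sum_{g\in G}g^*\omega$. Under the identification $H^p_c(Y)=H^p(G;\bQ G)$, it is induced by the augmentation $\bQ G\to\bQ$.

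\begin{cor}\label{cor:compact}
Let $p\geq2$ be even, and let $P_1,\ldots,P_p$ be halfspaces such that $\omega:=\omega_{P_1}\wedge\cdots\wedge\omega_{P_p}$ has compact support. Then $\trf[\omega]$ is a surface class.
\end{cor}

\begin{proof}
We may assume that $\omega\neq0$. Then the hyperplanes $H_i$ of the $P_i$ are distinct, and their intersection is nonempty and compact. Choose $G'$ as in (C2).

The product $[P_1]_{G'}\cup\cdots\cup[P_p]_{G'}$ is represented by the sum of the forms $\omega_{Q_1}\wedge\cdots\wedge\omega_{Q_p}$, taken over all tuples with $Q_i\in G'P_i$ whose hyperplanes have a common point. These tuples correspond bijectively to the components of $\bigcap_i\bigcup_{g\in G'}gH_i$. The group $G'$ permutes these components transitively, by (C2). It permutes them freely, since they are compact and $G'$ is torsion-free.

Hence the product is represented by $\sum_{g\in G'}g^*\omega$, and its transfer to $G$ is $\trf[\omega]$. Now apply Proposition \ref{prop:twohyperplanes} and Lemma \ref{lem:surfaceclasses}.
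\end{proof}

\subsection{Separating closed subsets of the boundary}

The next lemma merges two crossing halfspaces into one. The new wall is a crooked hyperplane of the kind introduced in \cite{FioravantiHagen}.

\begin{lem}\label{lem:merge}
Let $B\subset\partial G$ be closed. Let $P_1,P_2$ be halfspaces whose hyperplanes $H_1,H_2$ cross, with $\Lambda P_i\cap B=\emptyset$. Then some refinement of $Y$ has a halfspace $Q$ with
\[
P_1^\infty\cup P_2^\infty\subset Q^\infty\quad\text{and}\quad\Lambda Q\cap B=\emptyset.
\]
\end{lem}

\begin{proof}
Fix $o\in H_1\cap H_2$. Let $L\geq R$, and let $G'$ be $L$-sparse. Cut $Y$ along the $G'$-translates of $H_i$, and let $Y_i$ be the closed piece which contains $H_i$ and is disjoint from $P_i$. Let $\cF_i$ be the set of translates which bound $Y_i$. For $J\in\cF_i$, let $P_J$ be the halfspace of $J$ disjoint from $Y_i$. Thus
\[
Y_i=Y\setminus\bigcup_{J\in\cF_i}P_J .
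\]
Let $\cC$ be the component of the crossing graph of $\cF_1$ and $\cF_2$ which contains $H_1$ and $H_2$. Put
\[
P:=\bigcup_{J\in\cC}P_J,\qquad U:=\bigcup_{J\in\cC}J.
\]
Then $P\supset P_1\cup P_2$. The complement $Y\setminus P$ is closed, convex and contains $o$, and the frontier of $P$ is $W:=U\setminus P$. Each cube which meets $P$ has a vertex in $P$, and similarly for $Y\setminus P$. So neither limit set changes when we pass to vertex sets. In view of (C3), the following three claims show that $Q=P^+$ works.

\medskip
\emph{Claim 1: $W$ is quasiconvex.} A geodesic between points of $W$ lies in $Y\setminus P$. By Lemma \ref{lem:forest} (2), each of its points is within $D$ of $U\subset\overline P$, and hence within $D$ of $W$.

\medskip
\emph{Claim 2: the stabilizer $K\subset G'$ of the triple $(Y_1,Y_2,\cC)$ acts cocompactly on $W$.} We first check that $W\subset Y_1\cap Y_2$. By symmetry, consider a point $x\in J$ with $J\in\cC\cap\cF_1$. Then $x\in Y_1$. If $x\notin Y_2$, then $x\in P_{J'}$ for some $J'\in\cF_2$. Now $J$ also meets $Y_2$, because it crosses some member of $\cF_2$. So $J$ crosses $J'$, whence $J'\in\cC$ and $x\notin W$.

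Let $C$ be compact with $G'C=Y$. If $g\in G'$ and $gW$ meets $C$, then $gY_1$, $gY_2$ and some member of $g\cC$ all meet $C$. There are only finitely many possibilities for these data, and they determine the coset $gK$. So $W$ is covered by the $K$-translates of finitely many translates of $C$. By Claim 1, $K$ is then also quasiconvex.

\medskip
\emph{Claim 3: $\Lambda P\cap B=\emptyset$ if $L$ is large.} Let $y\in P_J$ with $J\in\cC\setminus\{H_1,H_2\}$. After possibly exchanging the indices, there is a path without backtracking
\[
J_0=H_2,\ J_1=H_1,\ J_2,\ \ldots,\ J_k=J,\qquad k\geq2.
\]
Apply Lemma \ref{lem:forest} (1) with $x_0=o$ and $x_{k+1}=y$. This is allowed, since $x_{k-1}$ lies in $J_{k-2}$, which is disjoint from $P_J$.

The point $x_2$ lies in $H_1\cap J_2$, so $d(o,x_2)>L$, and $[o,y]$ passes within $D$ of $x_2$. The distance to $H_1$ is a convex function. So the initial segment of $[o,y]$ of length $L-D$ stays within $D$ of $H_1$.

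Passing to limits, we find that for each $b\in\Lambda P\cap B$, the initial segment of length $L-D$ of the ray $[o,b)$ stays within $D$ of $H_1$ or of $H_2$. If such points $b$ existed for arbitrarily large $L$, they would accumulate at a point of $B\cap(\Lambda H_1\cup\Lambda H_2)$. But this set is empty.
\end{proof}

\begin{prop}\label{prop:separate}
Let $A,B\subset\partial G$ be disjoint, nonempty and closed. Each cubulation has a refinement containing finitely many pairwise disjoint halfspaces $P_1,\ldots,P_r$ with
\begin{equation}\label{eqn:separate}
A\subset P_1^\infty\cup\cdots\cup P_r^\infty\quad\text{and}\quad\Lambda P_j\cap B=\emptyset\text{ for all }j.
\end{equation}
\end{prop}

\begin{proof}
Fix a vertex $o$, and let $a\in A$. The ray $[o,a)$ crosses hyperplanes arbitrarily far from $o$. Let $P$ be the halfspace of such a hyperplane which does not contain $o$. Then $a\in P^\infty$, since otherwise the closed convex set $Y\setminus P$ would contain the ray. As $P$ is convex, the visual diameter of $\Lambda P$ tends to zero as $d(o,P)\to\infty$. So we can arrange that $\Lambda P\cap B=\emptyset$. By compactness of $A$, some finite family of halfspaces satisfies \eqref{eqn:separate}.

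Among all such families in all refinements, choose one with $r$ minimal. No two of its hyperplanes cross, by Lemma \ref{lem:merge} and because refining preserves limit sets. No member contains another. The closures of two members cannot cover the cube complex, since $B\neq\emptyset$. Hence the members are pairwise disjoint.
\end{proof}

\subsection{Classes of top degree}

\begin{proof}[Proof of Theorem \ref{thm:cubulated}]
Let $p=2m$. Since $\cd_\bQ G=p$, the functor $H^p(G;-)$ is right exact on $\bQ G$-modules. So $\trf:H^p_c(Y)\to H^p(BG)$ is onto. The compactification $\overline Y=Y\cup\partial G$ is contractible, so the connecting map $\delta:\check H^{p-1}(\partial G)\to H^p_c(Y)$ is an isomorphism. The composition $\trf\circ\delta$ does not depend on $Y$, because an equivariant map between two cubulations extends continuously by the identity of $\partial G$.

Each class in $\check H^{p-1}(\partial G)$ is pulled back from a finite polyhedron. As $p-1$ is odd, Serre's theorem \cite{Serre} shows that it is a rational multiple of $F^*\iota$, for some map
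\[
F=(F_1,\ldots,F_p):\partial G\to\partial[0,1]^p\cong S^{p-1}
\]
and a generator $\iota\in H^{p-1}(S^{p-1})$. So it suffices to show that $\trf(\delta F^*\iota)$ is a surface class. We may assume that $F$ is onto, since otherwise it is nullhomotopic.

The sets $A_i:=F_i^{-1}(1)$ and $B_i:=F_i^{-1}(0)$, $1\leq i\leq p$, cover $\partial G$. Apply Proposition \ref{prop:separate} to the pairs $(A_i,B_i)$, one after the other. This yields a cubulation $Y$ and, for each $i$, pairwise disjoint halfspaces $P_{ij}$ which satisfy \eqref{eqn:separate} for $(A_i,B_i)$. Put
\[
h_i:=\sum_jf_{P_{ij}},\qquad h=(h_1,\ldots,h_p):Y\to[0,1]^p.
\]
Each point of $A_i$ has a neighbourhood in $\overline Y$ on which one of the functions $f_{P_{ij}}$ is $1$ and the others are $0$. Each point of $B_i$ has a neighbourhood on which they all vanish. Hence $h$ sends the complement of a compact set into $\partial[0,1]^p$. Moreover, each summand in
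\begin{equation}\label{eqn:expand}
dh_1\wedge\cdots\wedge dh_p=\sum_{j_1,\ldots,j_p}\omega_{P_{1j_1}}\wedge\cdots\wedge\omega_{P_{pj_p}}
\end{equation}
has compact support.

Extend $F$ to $\overline F:\overline Y\to[0,1]^p$, and let $c$ be the centre of the cube. Near each point of $\partial G$, there is an index $i$ such that $h_i$ and $\overline F_i$ are both larger, or both smaller, than $\frac12$. So the linear homotopy from $h$ to $\overline F|_Y$ avoids $c$ outside a compact set. The two maps therefore pull back the generator of $H^p([0,1]^p,[0,1]^p\setminus c)$ to the same element of $H^p_c(Y)$.

For $\overline F$, this element is $\pm\delta F^*\iota$. For $h$, it is represented by \eqref{eqn:expand}. By Corollary \ref{cor:compact}, its transfer is a surface class.
\end{proof}

\begin{rem}
The hypothesis on $\cd_\bQ G$ was used only for the surjectivity of $\trf$. In each even degree $p\geq2$, the proof shows that the image of $H^p(G;\bQ G)\to H^p(BG)$ consists of surface classes.
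\end{rem}

\section{The case of \texorpdfstring{$3$}{3}-manifold groups}\label{sec:three}

For a closed aspherical $3$-manifold, degree two is not the top degree, and we use a different source of classes in $V^2$.

\begin{lem}\label{lem:euler}
Let $N$ be a closed oriented $3$-manifold which fibres over $S^1$, with connected fibre $S$ of genus at least $2$. The Euler class $e\in H^2(N)$ of the tangent bundle along the fibres lies in $V^2(\pi_1(N))$.
\end{lem}

\begin{proof}
For an oriented surface bundle $\pi:E\to N'$ over a closed aspherical $3$-manifold, put $\kappa(E):=\pi_!(e(T_vE)^2)\in H^2(N')$. For degree reasons, $\pi_!\cL(T_vE)=\frac1{12}\kappa(E)$. If $M$ is a mapping torus and $f:M\to N'$ is smooth, then $f^*E$ is a mapping torus and so has signature zero. By \eqref{eqn:totalspace} and the signature theorem,
\begin{equation}\label{eqn:kappa}
\kappa(E)\in V^2(\pi_1(N')).
\end{equation}

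Now consider the $S$-bundle $E=N\times_{S^1}N\to N$. Its diagonal section $s$ satisfies $s^*e(T_vE)=e$. With $F:=\pi_1(S\setminus\{*\})$, there is an extension
\[
1\to F\to\pi_1(E\setminus s(N))\to\pi_1(N)\to1.
\]
Choose an epimorphism $\chi:F\to\Sym_3$ which sends the loop around the puncture to a $3$-cycle. The subgroup $\ker\chi$ has finitely many conjugates. So after pulling $E$ back to a finite cover $N'\to N$, we may assume that it is normal. Conjugation on $F/\ker\chi$ then extends $\chi$ to a homomorphism
\[
\pi_1(E\setminus s(N'))\to\mathrm{Aut}(\Sym_3)=\Sym_3.
\]

The associated threefold cover completes to a surface bundle $\hat E\to N'$ with a fibrewise branched cover $q:\hat E\to E$. This cover is totally ramified along a section $\hat s$ lying over $s$, and unramified elsewhere. Let $\nu\in H^2(\hat E)$ be dual to $\hat s$. The normal line bundle of $\hat s$ is a cube root of that of $s$, and the fibrewise derivative of $q$ vanishes to second order along $\hat s$. Hence
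\[
\hat s^*\nu=\tfrac13e,\qquad e(T_v\hat E)=q^*e(T_vE)-2\nu.
\]
Squaring and integrating over the fibres gives
\[
\kappa(\hat E)=3\kappa(E)-4e+\tfrac43e=3\kappa(E)-\tfrac83e\in H^2(N').
\]
The claim follows from \eqref{eqn:kappa} and Lemma \ref{lem:formal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Consider the class of groups $G$ for which each atoroidal class lies in $V^2(G)$. By Lemma \ref{lem:formal}, it is closed under retracts, finite index overgroups and finite free products. A compact $3$-manifold is a retract of its double. So after passing to the orientation cover and using the prime decomposition, it remains to treat $G=\pi_1(N)$ with $N$ closed, oriented and aspherical. The other prime summands have finite or cyclic fundamental group, with trivial $H^2$.

Let $\alpha\in H_2(N)$ be annihilated by $V^2(G)$. We must show that $\alpha$ is a linear combination of images of tori. By Lemma \ref{lem:formal}, we may replace $N$ by a finite cover and $\alpha$ by its transfer. It is enough to show that the Thurston norm $x(\alpha)$ vanishes \cite{Thurston}. By geometrization, there are three cases.

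\medskip
\emph{Case 1: $N$ is hyperbolic or has a hyperbolic JSJ piece.} Then $G$ is virtually special \cite{Agol13,PrzytyckiWise}. If $\alpha\neq0$, then by \cite[Theorem 5.1]{Agol08} there is a finite cover in which $\alpha$ lies in the closed cone over a fibred face of the Thurston norm ball. The fibres have genus at least $2$. On this cone, $x=|\langle e,-\rangle|$, where $e$ is the Euler class of one of the fibrations \cite{Thurston}. So $x(\alpha)=0$ by Lemma \ref{lem:euler}.

\medskip
\emph{Case 2: $N$ is geometric, but not hyperbolic.} After passing to a finite cover, $N$ is a torus bundle over $S^1$ or a circle bundle over $\Sigma_g$ with $g\geq2$. For a torus bundle, the Wang sequence shows that $H_2(N)$ is spanned by tori. For a circle bundle, $\alpha$ maps to zero in $H_2(\Sigma_g)$, because $V^2(\Gamma_g)=H^2(\Sigma_g)$. By the Gysin sequence, $\alpha$ is then a combination of vertical tori.

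\medskip
\emph{Case 3: $N$ is a non-geometric graph manifold.} After passing to a finite cover, each JSJ piece is a product $N_v=S_v\times S^1$, where $S_v$ is a compact oriented surface of genus at least $2$ \cite{KapovichLeeb}. Let $\hat S_v$ be obtained by capping off the boundary of $S_v$, and choose a disc in $\hat S_v$ which contains all the caps. The projection $N_v\to S_v$ extends to a map $N\to\hat S_v$ which sends the complement of $N_v$ into this disc. As before, $\alpha$ maps to zero in $H_2(\hat S_v)$.

This means that the image $\alpha_v$ of $\alpha$ in
\[
H_2(N_v,\partial N_v)=H_2(S_v,\partial S_v)\oplus\bigl(H_1(S_v,\partial S_v)\otimes H_1(S^1)\bigr)
\]
lies in the second summand. So $\alpha_v$ is a combination of vertical annuli and tori, and $x(\alpha_v)=0$. The Thurston norm is additive over the JSJ decomposition \cite[Proposition 3.5]{EisenbudNeumann}, and hence $x(\alpha)=0$.
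\end{proof}

\section{An unbounded example}\label{sec:unbounded}

The proof of Theorem \ref{thm:unbounded} needs only unitary representations. It relies on the following property of mapping tori.

\begin{lem}\label{lem:pieces}
Let $\theta:M\to S^1$ be a $2m$-dimensional mapping torus, and let $W$ be a flat unitary bundle on $M$. Let $L_\lambda$ be the pullback along $\theta$ of the flat line bundle with holonomy $\lambda\in\mathrm{U}(1)$. For all but finitely many $\lambda$, each compact codimension zero submanifold $M_0\subset M$ has twisted signature $\sign(M_0;W\otimes L_\lambda)=0$.
\end{lem}

\begin{proof}
The monodromy has finitely many eigenvalues on the cohomology of the fibre with coefficients in $W$. By the Wang sequence, $H^*(M;W\otimes L_\lambda)=0$ for all but finitely many $\lambda$. The intersection form on $H^m(M_0,\partial M_0;W\otimes L_\lambda)$ is pulled back from $H^m(M;W\otimes L_\lambda)$, so it is then zero.
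\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
Let $a,b$ and $c,d$ be the standard generators of the two copies of $H$, so that $z=[a,b]=[c,d]$ generates $Z$. The relation $[a^j,b]=z^j=[c^j,d]$ defines a map $\Sigma_2\to BG$ on which $u$ takes the value $\pm j$. As $j$ is arbitrary and the genus is fixed, $u$ is not bounded.

Let $M$ be a mapping torus of dimension $2m\equiv2\pmod4$, and let $f:M\to BG$. Model $BG$ by a double mapping cylinder. By transversality, $M=M_0\cup_NM_1$, where $f$ maps $N$ to $BZ=S^1$. If $\xi\in H^1(BZ;\bZ)$ is the generator, then
\[
\sign_u(M,f)=\pm\sigma,\qquad\sigma:=\sign_\xi(N,f|_N).
\]

For $\ell\geq1$, the clock and shift matrices define a unitary representation of $H$ of dimension $\ell$, in which $z$ acts as the scalar $e^{2\pi i/\ell}$. Via the fold map $G\to H$, it gives a flat bundle $W_\ell$ on $M$. The restriction $W_\ell|_N$ is a sum of $\ell$ copies of the flat line bundle $K_\ell$ with holonomy $e^{2\pi i\xi/\ell}$. Fix $\ell$, and choose $\lambda$ so that Lemma \ref{lem:pieces} applies both to $W_\ell$ and to the trivial line bundle.

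Choose a metric on $M_0$ which is a product near $N$. Write $\eta(N;W)$ for the eta invariant of the twisted odd signature operator on even forms. For a flat unitary bundle $W$ on $M_0$, the signature theorem of \cite{APSII} reads $\sign(M_0;W)=-\eta(N;W)$. There is no local term, because $\dim M_0$ is not divisible by $4$. Therefore
\begin{equation}\label{eqn:eta}
\eta(N;K_\ell\otimes L_\lambda)=0=\eta(N;L_\lambda).
\end{equation}

On $N\times[0,1]$, interpolate between the flat connections of $L_\lambda$ and $K_\ell\otimes L_\lambda$, using a function $\beta:[0,1]\to[0,1]$ which is $0$ near $0$ and $1$ near $1$. The Chern character form is $1\pm\frac1\ell\,d\beta\wedge\xi$, where $\xi$ now denotes a closed $1$-form on $N$. So the index density of the twisted signature operator has integral $\pm2^m\sigma/\ell$.

The boundary operator consists of two copies of the odd signature operator on even forms. By \eqref{eqn:eta}, the boundary correction in the index theorem of \cite{APSI} is therefore an integer. Thus $2^m\sigma/\ell\in\bZ$ for each $\ell$, which forces $\sigma=0$.
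\end{proof}

\begin{rem}
Boundedness is not sufficient either. If $N$ is a closed fibred hyperbolic $3$-manifold, the top class of $N\times N$ is bounded. It does not lie in $V^6$, since $N\times N$ is itself a mapping torus.
\end{rem}

\section{Nontriviality results}\label{sec:nontriviality}

The remaining statements follow by taking products, as in \cite[\S4]{Ebert}. We use the following consequence of \cite{GRW}, which is \cite[Lemma 4.6]{Ebert} for the trivial group. If $m\geq1$ and $4l\geq2m$, there is a bundle $E_0\to X_0$ of closed oriented $2m$-manifolds with $\kappa_{\cL_l}(E_0):=\pi_!\cL_l(T_vE_0)\neq0$.

\begin{proof}[End of the proof of Theorem \ref{thm:criterion}]
Let $M\to S^1$ be a mapping torus with $\sign_u(M,f)\neq0$, and write $\dim M=4j+p$. Then $\kappa_{\cL_j,u}(M,f)\in H^1(S^1)$ is nonzero, and $\kappa_{\cL_i,u}(M,f)=0$ for $i\neq j$.

Write $n=\dim M-1+2m$ with $m\geq1$, and put $l=k-j$. By parity, $4k+p\geq n+1$, which means that $4l\geq2m$. Take $E_0\to X_0$ as above. The bundle $M\times E_0\to S^1\times X_0$ has $n$-dimensional fibres, and the multiplicativity of $\cL$ gives
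\[
\kappa_{\cL_k,u}(M\times E_0,f\circ\mathrm{pr}_M)=\pm\kappa_{\cL_j,u}(M,f)\times\kappa_{\cL_l}(E_0)\neq0.\qedhere
\]
\end{proof}

Theorem \ref{thm:main} (3) is the special case $M=T^2$.

\end{document}
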